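\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle#1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Optimal growth for the Schr\"odinger--KdV system]{On the optimal growth of Sobolev norms for the periodic Schr\"odinger--Korteweg--de Vries system}
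\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine optimal growth rates of higher Sobolev norms for the Schr\"odinger--Korteweg--de Vries system on the circle, when the conservation laws control the $H^1\times H^1$ norm. In $H^k\times H^1$, $1<k<5/2$, solutions grow at most like $t^{4(k-1)/5}$, and this bound is attained up to a constant on every ball of data centered at the origin. In $H^1\times H^s$, $9/4<s\leq 3$, they grow at most like $t^{2s/3-1}$, and any smaller bound fails for generic solutions. The new ingredients are an estimate for each Fourier mode of a large long wave, obtained from Hill's operator, and an exact convexity identity for the infinite chain of resonant triads.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of the Schr\"odinger--Korteweg--de Vries (NLS-KdV) system
\begin{align}\label{sys}
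\begin{cases}
i\partial_tu+\partial_x^2u=\alpha uv+\beta|u|^2u,\qquad x\in\T=\R/2\pi\Z,\\
\partial_tv+\partial_x^3v+\frac12\partial_x(v^2)=\gamma\partial_x(|u|^2),\\
u(0)=u_0,\quad v(0)=v_0.
\end{cases}
\end{align}
The short wave $u$ is complex, the long wave $v$ is real with mean zero, and the real constants $\alpha,\beta,\gamma$ always satisfy $\alpha\gamma>0$. We write $\cH^{k,s}$ for the space of such data in $H^k\times H^s$. The system describes resonant interactions of short and long waves in fluids and plasmas, and it is not completely integrable \cite{BB}.

We first recall what is known. On the line, after the work of M. Tsutsumi \cite{Ts}, Bekiranov, Ogawa and Ponce \cite{BOP}, and Corcho and Linares \cite{CL}, local well-posedness at the endpoint $L^2\times H^{-3/4}$ was obtained by Guo and Wang \cite{GW}. The range of indices was later enlarged in \cite{Wu,CLS,BCZ}. On the circle, Arbieto, Corcho and Matheus \cite{ACM} proved local well-posedness for $s\geq0$, $-1/2\leq k-s\leq3/2$, $1+s\leq4k$, and global well-posedness in $H^1\times H^1$. They also found the resonant triads that limit the periodic local theory.

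The $H^1\times H^1$ norm stays bounded, so the next question is how fast higher norms can grow, that is, how fast energy can move to high frequencies. For many dispersive equations polynomial upper bounds go back to Bourgain \cite{Bo} and Staffilani \cite{St}, and growing solutions were constructed in \cite{CKSTT,Ha}. Matching upper and lower bounds are known in few cases. Among them are a quadratic Szeg\H{o} equation \cite{Th}, coupled lowest Landau level equations \cite{ST} and, very recently, the cubic NLS on $\T^2$ \cite{Ch,Note}. We obtain matching bounds for \eqref{sys}. Below, $(u,v)$ is the global $\cH^{1,1}$ solution and $t\geq0$.

\begin{theorem}\label{thm1}
Let $1<k<5/2$ and $R>0$. There are $C,c>0$, depending only on $k,R,\alpha,\beta,\gamma$, such that the following hold.

(a) Upper bound. If $(u_0,v_0)\in\cH^{k,1}$ and $\norm{(u_0,v_0)}_{\cH^{1,1}}\leq R$, then
\[\norm{u(t)}_{H^k}\leq C\big(\norm{u_0}_{H^k}+\jb{t}^{4(k-1)/5}\big).\]

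(b) Optimality. For every sufficiently large $T$ there are a constant $u_0$ and a trigonometric polynomial $v_0$ with $\norm{(u_0,v_0)}_{\cH^{k,1}}\leq R$ and
\[\sup_{0\leq t\leq T}\norm{u(t)}_{H^k}\geq c\,T^{4(k-1)/5}.\]
\end{theorem}

\begin{theorem}\label{thm2}
Let $9/4<s\leq3$.

(a) Upper bound. If $(u_0,v_0)\in\cH^{1,s}$ and $\norm{(u_0,v_0)}_{\cH^{1,1}}\leq R$, then
\[\norm{v(t)}_{H^s}\leq C\big(\norm{v_0}_{H^s}+\jb{t}^{2s/3-1}\big),\qquad C=C(s,R,\alpha,\beta,\gamma).\]

(b) Optimality. Let $\omega(t)>0$ tend to zero as $t\to\infty$. For all data in a dense $G_\delta$ subset of $\cH^{1,s}$,
\[\limsup_{t\to\infty}\frac{\norm{v(t)}_{H^s}}{\omega(t)\,t^{2s/3-1}}=\infty.\]
\end{theorem}

No smallness and no sign of $\beta$ are assumed. The range of $k$ covers, except for its endpoint, all the spaces $H^k\times H^1$ above the energy space that are treated in \cite{ACM}. In Theorem \ref{thm1}(b) the data depend on $T$, and we do not prove that a single solution attains that rate. We also do not address the line.

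The proofs rest on the following picture. The resonance function of the coupling terms is $\xi(\xi^2+\xi+2\eta)$, where $\xi$ is the frequency of $v$ and $\eta,\eta+\xi$ are those of $u$. Put
\[\eta_n=-n(n+1)/2,\qquad n\geq0.\]
The resonant triads form one chain, in which the mode $n$ of $v$ links the modes $\eta_{n-1}$ and $\eta_n$ of $u$. For $v\in H^1$, a typical coefficient with $n\sim N$ has size at most $N^{-3/2}$. Crossing $N$ links therefore takes time $N^{5/2}$ and leads to frequency $N^2$. This is the origin of the exponent $4/5$.

There are two difficulties. First, a single coefficient of $v$ may be as large as $N^{-1}$. If such a peak could follow $u$ along the chain, the growth would be faster. To exclude this we must control each mode of $v$ up to time $N^{5/2}$, although the term $v\partial_xv$ acts on it in time $N^{-1}$. We do so with an invariant plane of Hill's operator. The key observation is that the square of a suitable function in this plane solves an equation with constant coefficients, up to a very small error. Second, in a cascade of optimal size the short wave absorbs a fixed fraction of the long wave, so the problem is not perturbative. Rather than approximate a particular orbit, we show that the mean position on the chain is a convex function of time, see \eqref{convex}.

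Several tools are borrowed. Differentiation by parts and modified energies are used as in \cite{BIT,CKO}. The spectrum of Hill's operator is a standard tool for perturbed KdV equations \cite{HK}. Our Fourier analysis of it is close to \cite{KM}, and the transport of eigenfunctions is Kato's \cite{Ka}. The Baire argument is modelled on \cite{Ha}, and the data in Section 4 are suggested by perfect state transfer in spin chains \cite{CDEL}.

Sections 2 and 3 contain the estimates for the long wave and the short wave. Section 4 constructs the cascade, and the theorems are proved in Section 5.

\subsection*{Notations}
Multiplying $u$ by a constant and changing $\beta$, we assume from now on that $\gamma=\alpha$. Integrals over $\T$ use the normalized measure, and $f=\sum\wh f_\xi e^{i\xi x}$. We let $P_{\geq M}$ be the projection onto $|\xi|\geq M$, and write $\norm{f}_p=\norm{f}_{L^p}$ and $\norm{f}_\cA=\sum|\wh f_\xi|\les\norm{f}_{H^1}$. A dot denotes $\partial_t$ and a prime $\partial_x$. Set
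\[\rho=|u|^2,\quad V=\alpha v+\beta\rho,\quad \sigma=\alpha\rho-\tfrac12v^2,\quad a_n=\wh u_{\eta_n}.\]
Then \eqref{sys} reads
\begin{equation}\label{four}
(\partial_t+i\eta^2)\wh u_\eta=-i\wh{(Vu)}_\eta,\qquad(\partial_t-i\xi^3)\wh v_\xi=i\xi\wh\sigma_\xi .
\end{equation}
By \eqref{four}, a product $X$ of Fourier coefficients satisfies $\dot X=i\Omega X+\cdots$, where in each remaining term one $u$ is replaced by $-iVu$, or one $v$ by $\sigma'$. Differentiation by parts means solving this identity for $X$ when $\Omega\neq0$. We always apply it term by term and integrate in time before summing. The resulting sums converge absolutely, so $H^1$ regularity suffices.

From \cite{ACM} we use that the flow on $\cH^{1,1}$ is global and continuous, and conserves $\norm{u}_2$, $\int\big(v^2-2\Im(\bar uu')\big)$ and
\[\int\Big(|u'|^2+\tfrac12v'^2+\alpha v|u|^2+\tfrac\beta2|u|^4-\tfrac16v^3\Big).\]
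The Gagliardo--Nirenberg inequality, with a continuity argument for small data, then gives
\begin{equation}\label{H1}
\sup_t\norm{(u,v)(t)}_{\cH^{1,1}}\leq C(R)\norm{(u_0,v_0)}_{\cH^{1,1}}\quad\text{if }\norm{(u_0,v_0)}_{\cH^{1,1}}\leq R.
\end{equation}
Outside Section 4, implicit constants may depend on $R$, and $n_0=n_0(R)$ is a large power of $2$. In particular $\norm{Vu}_{H^1}+\norm{\sigma}_{H^1}+\norm{\dot\rho}_{H^{-1}}\les1$.

\section{Estimates for the long wave}

In this section we find the effective equation for one Fourier mode of $v$. Fix $n\geq n_0$ and put $p_j=j^2+3nj+3n^2\sim n^2+j^2$, so that $jp_j=(n+j)^3-n^3$.

\begin{lemma}\label{hill}
There are locally Lipschitz functions $Z(t)$ and $\psi_j(t)$, $j\in\Z\setminus\{0\}$, with the following properties, where $\Theta=\psi_{-n}$.

(a) $|\Theta|=1+O(n^{-2})$, $\ \sum_j|j+n||\psi_j|\les n^{-1}$, and
\[|Z-\Theta\wh v_n|\les n^{-1}\norm{P_{\geq n/8}v}_2+n^{-4}.\]

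(b) $\dot Z=-i\alpha\sum_jj\psi_j\wh\rho_{-j}+O(n^{-4})$.

(c) $\dot\Theta=-in^3\Theta+O(n^{-2})$, and $\dot\psi_j=ijp_j\psi_j+jE_j$ with $\norm{E}_{\ell^2}\les n^{-2}$.
\end{lemma}

\begin{proof}
The function $q=-v/6$ has mean zero and satisfies
\begin{equation}\label{fkdv}
\dot q=-q'''+6qq'+F,\qquad\norm{q}_{H^1}+\norm{F}_2\les1,
\end{equation}
with $F=-\alpha\rho'/6$. In Steps 1--3 we consider any real solution of \eqref{fkdv} with mean zero which is $C^1$ in time with values in $C^\infty$.

\emph{Step 1. A moving frame.} Let $L=-\partial_x^2+q$ and $B=-4\partial_x^3+6q\partial_x+3q'$ act on functions with $\phi(x+2\pi)=(-1)^n\phi(x)$. Then $\dot L=[B,L]+F$. Two eigenvalues of $L$ are $n^2/4+O(1)$, and the others are at distance $\ges n$ from them. Let $\cE(t)$ be the span of the two corresponding eigenfunctions. It is invariant under conjugation and is $C^1$ in $t$.

Choose $\phi(0)\in\cE(0)$ with $\int|\phi|^2=1$ and $\int\phi^2=0$. Define $\phi(t)\in\cE(t)$ by the condition
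\[\chi:=\dot\phi-B\phi\perp\cE(t),\]
which is a linear ODE for the coordinates of $\phi$. Since $B$ is real and antisymmetric, both normalizations persist. Thus $\phi,\bar\phi$ is an orthonormal basis of $\cE$, and
\begin{equation}\label{eig}
L\phi=\lambda\phi+z\bar\phi,\qquad\lambda=n^2/4+\mu,\qquad|\mu|+|z|\les1 .
\end{equation}
Applying $\partial_t-B$ gives
\begin{equation}\label{chi}
(L-\lambda)\chi-z\bar\chi=-F\phi+\dot\lambda\phi+\dot z\bar\phi .
\end{equation}
In particular $\dot z=\int F\phi^2$ and $\dot\lambda=\int F|\phi|^2$.

\emph{Step 2. Estimates at a fixed time.} Write $\phi=e^{-inx/2}f$, with $f$ periodic. Then \eqref{eig} becomes
\begin{equation}\label{feq}
-f''+inf'+qf=\mu f+ze^{inx}\bar f,
\end{equation}
that is,
\begin{equation}\label{ffour}
\xi(\xi-n)\wh f_\xi=-\wh{(qf)}_\xi+\mu\wh f_\xi+z\ov{\wh f_{n-\xi}}.
\end{equation}
Let $f^\perp$ be the part of $f$ with $\xi\neq0,n$, and set $\varphi(M)=\norm{P_{\geq M}f^\perp}_2$. Since $\sum_{\xi\neq0,n}|\xi(\xi-n)|^{-2}\les n^{-2}$, we have $\norm{f^\perp}_\cA\les n^{-1}$. Also $\norm{f^\perp}_{H^1}\les1$. The identity $\sum\wh f_\xi\wh f_{n-\xi}=\int\phi^2=0$ gives $|\wh f_0\wh f_n|\les n^{-1}\varphi(n/2)\les n^{-2}$. Conjugating $\phi$ exchanges $|\wh f_0|$ and $|\wh f_n|$. By continuity in time we may therefore assume that, for all $t$,
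\[|\wh f_0|=1+O(n^{-2}),\qquad|\wh f_n|\les n^{-1}\varphi(n/2)\les n^{-2}.\]
Then $\norm{qf}_{H^1}\les1$. Dividing \eqref{ffour} by $\xi-n$ and summing, we get
\begin{equation}\label{fprime}
\norm{f'}_\cA\les n^{-1}\norm{qf}_{H^1}+\norm{f^\perp}_\cA+n|\wh f_n|\les n^{-1}.
\end{equation}
Put $\Psi=\phi^2=e^{-inx}f^2$ and $\Theta=\wh\Psi_{-n}$. It follows that
\begin{equation}\label{psia}
\Theta=\wh f_0^{\,2}+O(n^{-2}),\qquad\sum_j|j+n||\wh\Psi_j|\les n^{-1}.
\end{equation}

Let $\tau=\norm{P_{\geq n/8}q}_2$. Taking $\xi=n$ in \eqref{ffour} gives
\[\big|z\ov{\wh f_0}-\wh f_0\wh q_n\big|\les n^{-1}\tau+\varphi(n/2),\]
so $|z|\les\tau+\varphi(n/2)\les n^{-1}$. For $M=n/8$ and $M=n/4$, \eqref{ffour} now yields $\varphi(2M)\les n^{-1}(\tau+\varphi(M))$. As $\varphi(n/8)\les n^{-2}$ by \eqref{fprime}, we obtain
\begin{equation}\label{zq}
|z-\Theta\wh q_n|\les n^{-1}\tau+n^{-4}.
\end{equation}

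Since $f=\wh f_0+O(n^{-1})$ uniformly, $\log f$ is periodic. Divide \eqref{feq} by $f$ and integrate. We have $\int q=0$ and, by \eqref{fprime}, $\int e^{inx}\bar f/f=O(n^{-2})$. Hence $\mu=-\int(f'/f)^2+O(n^{-3})$, and so
\begin{equation}\label{mu}
|\mu|\les n^{-2},\qquad\int(f'^2+\mu f^2)=O(n^{-3}).
\end{equation}

\emph{Step 3. The equation for $\Psi$.} By \eqref{eig},
\[2\phi B\phi=-8\phi\phi'''+6(q\phi^2)'=\partial_x\big(-\Psi''+6\phi'^2+6\lambda\Psi+6z|\phi|^2\big).\]
Moreover $\phi'^2=e^{-inx}f'^2-\frac{in}2\Psi'+\frac{n^2}4\Psi$. Therefore
\begin{equation}\label{Psieq}
\dot\Psi=\partial_x\big(-\Psi''-3in\Psi'+3n^2\Psi+6G\big)+2\phi\chi,
\end{equation}
where $G=e^{-inx}(f'^2+\mu f^2)+z(|f|^2-1)$. By \eqref{fprime} and \eqref{mu}, $\norm{G}_2\les n^{-2}$ and $|\wh G_{-n}|\les n^{-3}$.

Write $\chi=e^{-inx/2}g$. On $\cE^\perp$ we have $\norm{(L-\lambda)^{-1}}\les n^{-1}$, so \eqref{chi} gives $\norm{g}_2\les n^{-1}$. Orthogonality to $\phi$ and $\bar\phi$ then gives $|\wh g_0|+|\wh g_n|\les n^{-2}$. For $\xi\neq0,n$, \eqref{chi} shows that $\xi(\xi-n)\wh g_\xi+\wh f_0\wh F_\xi$ is $O(n^{-1})$ in $\ell^2$. Inserting these facts in \eqref{Psieq}, we find $\dot\Theta=-in^3\Theta+O(n^{-2})$ and
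\begin{equation}\label{Psij}
\partial_t\wh\Psi_j=ijp_j\wh\Psi_j-\frac{2\Theta\wh F_{n+j}}{j(n+j)}+jE_j\quad(j\neq0,-n),\qquad\norm{E}_{\ell^2}\les n^{-2}.
\end{equation}

\emph{Step 4. Conclusion.} The Fourier truncations of $q=-v/6$ satisfy \eqref{fkdv} with forcing terms that converge to $-\alpha\rho'/6$ in $L^2$, locally uniformly in time. For each $j$, the corresponding $z$ and $\wh\Psi_j$ are uniformly Lipschitz, and \eqref{psia} controls the tails in $j$. By the Arzel\`a--Ascoli theorem we obtain limits that satisfy the same bounds and, for almost every $t$, the same equations, including $\dot z=\sum\wh F_{-j}\wh\Psi_j$.

The middle term in \eqref{Psij} is now $\frac{i\alpha}{3j}\Theta\wh\rho_{n+j}$. For $|j|\geq n/2$ it can be included in $jE_j$. Put $Z=-6z$ and $\psi_j=\wh\Psi_j+\psi_j^\sharp$, where
\[\psi_j^\sharp=\frac{\alpha\Theta\wh\rho_{n+j}}{3j(n+j)^3}\quad\text{for }0<|j|<n/2,\qquad\psi_j^\sharp=0\quad\text{otherwise}.\]
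Since $\norm{\dot\rho}_{H^{-1}}\les1$, for $0<|j|<n/2$ we have $(\partial_t-ijp_j)\psi_j^\sharp=-\frac{i\alpha}{3j}\Theta\wh\rho_{n+j}$ up to $O(n^{-2})$ in $\ell^2$. This proves (c). Since $\norm{\psi^\sharp}_{\ell^1}\les n^{-4}$, (a) and (b) follow from \eqref{psia}, \eqref{zq} and the formula for $\dot z$.
\end{proof}

Next we remove the non-resonant part of the coupling term. Define
\[r_n^\Delta=\sum_{|\eta-\eta_n|\leq\Delta}\wh u_{\eta+n}\ov{\wh u_\eta},\qquad U_j=\sum_\eta|\wh u_\eta||\wh u_{\eta+j}|.\]
Note that $r_n^0=a_{n-1}\ov{a_n}$ and $\norm{\jb{j}U_j}_{\ell^2}\les1$.

\begin{proposition}\label{long}
Let $n\geq n_0$ and $0\leq\Delta\leq n$, and let $\Theta_n$ be the function $\Theta$ of Lemma \ref{hill}. There is a locally Lipschitz function $\zeta_n$ such that
\begin{gather}
|\zeta_n-\Theta_n\wh v_n|\les n^{-1}\norm{P_{\geq n/8}v}_2+n^{-2}U_n+n^{-4}\les n^{-2},\label{zeta1}\\
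\dot\zeta_n=i\alpha n\Theta_nr_n^\Delta+O(n^{-4}).\label{zeta2}
\end{gather}
\end{proposition}

\begin{proof}
For $j\neq0$ let $X_{j,\eta}=\psi_j\wh u_\eta\ov{\wh u_{\eta+j}}$ and $d=p_j+2\eta+j$. Then $\dot Z=-i\alpha\sum jX_{j,\eta}+O(n^{-4})$ and
\begin{equation}\label{Xdot}
\dot X_{j,\eta}=ijd\,X_{j,\eta}+jE_j\wh u_\eta\ov{\wh u_{\eta+j}}-i\psi_j\Big(\wh{(Vu)}_\eta\ov{\wh u_{\eta+j}}-\wh u_\eta\ov{\wh{(Vu)}_{\eta+j}}\Big).
\end{equation}
When $j=-n$ we have $d=2(\eta+j-\eta_n)$. Let $m(j,\eta)=0$ if $d=0$, or if $j=-n$ and $|d|\leq2\Delta$. Otherwise let $m=1/d$. We claim that
\begin{equation}\label{msym}
|m(j,\eta)-p_j^{-1}|\les p_j^{-2}\jb{\eta}\jb{\eta+j}.
\end{equation}
If $|2\eta+j|\leq p_j/2$, then $m=1/d$ and the left side is at most $2|2\eta+j|p_j^{-2}$. Otherwise $|\eta|,|\eta+j|\ges p_j$, and it suffices to use $|m|\leq1$.

Set $\zeta_n=Z+\alpha\sum mX_{j,\eta}$. By \eqref{msym} the sum is $O(n^{-2}\sum|\psi_j|U_j+n^{-4})$. Lemma \ref{hill}(a), applied separately to $|j|<n/2$ and $|j|\geq n/2$, gives $\sum_{j\neq-n}|\psi_j|U_j\les n^{-2}$. This proves \eqref{zeta1}.

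In $\dot\zeta_n$, the first term of \eqref{Xdot} cancels the terms of $\dot Z$ with $m\neq0$. The terms with $m=0$ and $j=-n$ add up to $i\alpha n\Theta_nr_n^\Delta$. In those with $d=0$ and $j\neq-n$ we have $|\eta|,|\eta+j|\ges p_j$, so they contribute $O(\sum_{j\neq-n}|j\psi_j|p_j^{-2})=O(n^{-4})$. By \eqref{msym}, the second term of \eqref{Xdot} contributes at most a constant times
\[\sum_j|jE_j|\big(p_j^{-1}U_j+p_j^{-2}\big)\les n^{-4}.\]
The third term has sum zero in $\eta$, because $V$ is real. So we may replace $m$ by $m-p_j^{-1}$ there, and we get the bound $n^{-4}\norm{\psi}_{\ell^1}\norm{Vu}_{H^1}\norm{u}_{H^1}\les n^{-4}$.
\end{proof}

\section{Estimates for the short wave}

In this section we show that mass reaches high frequencies essentially only through the resonant chain. We write $r_n=r_n^{n/4}$. Let $N\geq n_0$, $K=N^2$, $T\geq1$, and
\[Y(M)=\sup_{0\leq t\leq T}\norm{P_{\geq M}u(t)}_2\les M^{-1},\qquad y=Y(K/100).\]
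The intervals $|\eta-\eta_n|\leq n/4$ are disjoint, and so are their translates by $n$. Hence on $[0,T]$
\begin{equation}\label{rsum}
\sum_{N<n\leq2N}|r_n|\leq y^2\les N^{-4},\qquad\sum_{n>n_0}n^4|r_n|\les1 .
\end{equation}

Let $\theta_n(\eta)$ equal $1$ for $\eta\leq\eta_n+n/3$, equal $0$ for $\eta\geq\eta_{n-1}-n/3$, and be affine in between. For a set $S$ of integers in $(N,2N]$ define
\[h(\eta)=\frac1N\sum_{n\in S}\theta_n(-|\eta|),\qquad M_S=\sum_\eta h(\eta)|\wh u_\eta|^2 .\]
Then $0\leq h\leq\#S/N$, with $h=0$ for $|\eta|\leq K/2$ and $h=\#S/N$ for $|\eta|\geq3K$. The Lipschitz constant of $h$ is at most $3/K$.

\begin{lemma}\label{flux}
For $0\leq t\leq T$, uniformly in $S$,
\[\Big|M_S(t)-M_S(0)-\frac{2\alpha}N\sum_{n\in S}\int_0^t\Im\big(\ov{\wh v_n}\,r_n\big)\Big|\les T\big(N^{-3}y^2+N^{-6}y+N^{-10}\big).\]
\end{lemma}

\begin{proof}
By \eqref{four} and symmetrization, $\dot M_S=I+II$, where
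\begin{align*}
I&=-i\alpha\sum_{\xi,\eta}\big(h(\eta+\xi)-h(\eta)\big)\wh v_\xi\wh u_\eta\ov{\wh u_{\eta+\xi}},\\
II&=\frac{i\beta}2\sum_{\xi_1+\xi_3=\xi_2+\xi_4}\big(h(\xi_1)-h(\xi_2)+h(\xi_3)-h(\xi_4)\big)\wh u_{\xi_1}\ov{\wh u_{\xi_2}}\wh u_{\xi_3}\ov{\wh u_{\xi_4}}.
\end{align*}

The terms of $I$ oscillate with frequency $\xi D$, where $D=\xi^2+\xi+2\eta$. If $\xi=n>0$ and $|D|\leq n/2$, then $|\eta-\eta_n|\leq n/4$, and so $h(\eta)-h(\eta+n)=N^{-1}1_S(n)$. The terms with $\xi<0$ are the conjugates of those with $\xi>0$. Thus the region $|D|\leq|\xi|/2$ contributes exactly $\frac{2\alpha}N\sum_S\Im(\ov{\wh v_n}r_n)$.

In the remaining region we differentiate by parts. This leads to the form
\[\cB(g,u^1,u^2)=\sum_{|D|>|\xi|/2>0}\frac{|h(\eta+\xi)-h(\eta)|}{|\xi D|}\,|\wh g_\xi||\wh{u^1}_\eta||\wh{u^2}_{\eta+\xi}|,\]
evaluated at $(v,u,u)$, $(\sigma',u,u)$, $(v,Vu,u)$ and $(v,u,Vu)$.

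Suppose first that $|\xi|\leq K/4$. Then $|\eta|,|\eta+\xi|\geq K/4$ in every nonzero term, and the symbol is $O(K^{-1}|D|^{-1})$. For $|\xi|\leq N/2$ we have $|D|\ges K$. For $\pm\xi>N/2$ we have $|D|>N/4$, and $D$ is monotone in $\xi$ with increments $\ges N$, whether $\eta$ or $\eta+\xi$ is held fixed. In both cases
\[\sum_\xi\frac{|\wh g_\xi|}{|D|}\les\min\big(N^{-1}\norm{g}_2,\ N^{-2}\norm{g}_{H^1}\big).\]
Schur's test and the bound $\norm{P_{\geq K/4}(Vu)}_2\les K^{-1}$ show that this part of the four forms is $O(N^{-3}y^2+N^{-6}y)$.

Suppose next that $|\xi|>K/4$. In a nonzero term one of $|\eta|,|\eta+\xi|$ is at most $3K$, so $D\sim\xi^2$ and the symbol is $O(K^{-3})$. Also one of them is at least $K/2$. We put this factor and $g$ in $\ell^2$, and the other factor in $\ell^1$. This gives $O(K^{-3}y+K^{-5})$.

The terms of $II$ oscillate with frequency $-2(\xi_1-\xi_2)(\xi_1-\xi_4)$, and their symbol is $O(K^{-1}\min(|\xi_1-\xi_2|,|\xi_1-\xi_4|))$. So the resonant terms vanish, and differentiation by parts leads to a symbol of size
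\[O\big(K^{-1}/\max(|\xi_1-\xi_2|,|\xi_1-\xi_4|)\big),\]
with at most one factor $u$ replaced by $Vu$. In a nonzero term two of the $|\xi_i|$ are at least $K/6$. If some $|\xi_i|<K/100$, the symbol is $O(K^{-2})$. Putting the two highest factors in $\ell^2$ and the others in $\ell^1$ gives $O(K^{-3}y)$. If all $|\xi_i|\geq K/100$, the symbol is $O(K^{-1})$ and each $\ell^1$ norm is $O(K^{-1/2})$, which gives the same bound.
\end{proof}

We also need to follow a single mode. In the equation for $a_n$, the term $\wh v_\xi\wh u_{\eta_n-\xi}$ has the resonance function
\begin{equation}\label{Om}
\Omega_n(\xi)=\xi^3-(\eta_n-\xi)^2+\eta_n^2=\xi(\xi+n)(\xi-n-1).
\end{equation}
For all $n\geq0$ and $\xi\in\Z$ it satisfies
\begin{equation}\label{Omlow}
|\Omega_n(\xi)|\ges(n+1)^2\operatorname{dist}\big(\xi,\{0,-n,n+1\}\big).
\end{equation}

\begin{lemma}\label{mode}
For $n\geq n_0$,
\[\big|e^{i(\eta_n^2+2\beta\norm{u_0}_2^2)t}a_n(t)-a_n(0)\big|\les\jb{t}n^{-4}+n^{-2}\int_0^t\big(|\wh v_n|+|\wh v_{n+1}|\big).\]
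\end{lemma}

\begin{proof}
Write $\eta=\eta_n$. The resonant terms of $\wh{(Vu)}_\eta$ are
\[\alpha\big(\wh v_{n+1}a_{n+1}+\ov{\wh v_n}a_{n-1}\big)+\beta\big(2\norm{u_0}_2^2-|a_n|^2\big)a_n,\]
and $|a_{n\pm1}|,|a_n|\les n^{-2}$. After differentiation by parts, it suffices to show that
\[\sum_{\Omega_n(\xi)\neq0}\frac{|\wh g_\xi||\wh{u^1}_{\eta-\xi}|}{|\Omega_n(\xi)|}
+\sum_{\substack{\xi_1-\xi_2+\xi_3=\eta\\ \xi_1,\xi_3\neq\eta}}\frac{|\wh{u^1}_{\xi_1}||\wh{u^2}_{\xi_2}||\wh{u^3}_{\xi_3}|}{|\eta-\xi_1||\eta-\xi_3|}\les n^{-4}\]
whenever $\norm{g}_2,\norm{u^i}_{H^1}\les1$. In the first sum, for $|\xi|\leq|\eta|/2$ we use \eqref{Omlow} and $|\wh{u^1}_{\eta-\xi}|\les n^{-2}$. For larger $\xi$ we use $|\Omega_n|\ges n^6$. In the second sum, the terms with all $|\xi_i|\geq|\eta|/2$ give $O(|\eta|^{-3})$ by Cauchy--Schwarz. In the others the denominator is $\ges|\eta|$ and some $|\xi_i|\geq|\eta|/3$, so they give $O(|\eta|^{-2})$.
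\end{proof}

\section{A cascade along the resonant chain}

In this section implicit constants depend only on $\alpha,\beta$, and on $k$ where it appears.

\begin{proposition}\label{cascade}
There are $\delta_0>0$ and $C_0,N_0\geq1$ with the following property. Let $N\geq N_0$ be an integer, let $0<\ve\leq\delta_0N^{-2}$, and take
\[u_0=\ve,\qquad v_0=2\ve\sum_{n=1}^N\sqrt{n(1-n/N)}\,\cos nx .\]
Then at some time $0\leq t\leq T:=C_0\sqrt N/\ve$ we have $\norm{u(t)}_{H^k}\ges\ve N^{2k}$ for every $k\geq1$.
\end{proposition}

Put $\delta=\ve N^2\leq1$. We work on an interval $[0,T_*]\subset[0,T]$ on which
\begin{equation}\label{boot}
|\wh v_n|\leq2\ve\sqrt n\qquad\text{for all }n\geq1 .
\end{equation}
We have $\norm{u}_2=\ve$ and, by \eqref{H1}, $\norm{u}_{H^1}+\norm{v}_{H^1}\les\ve N^2$. Let $w$ be the primitive of $v$ with mean zero. Splitting frequencies at $N$ gives $\norm{v}_{H^{-a}}\les\ve N^{1-a}$ for $a=0,\frac12,\frac34$. Using also $H^{1/4}\subset L^4$, we get
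\begin{equation}\label{sizes}
\begin{gathered}
\norm{w}_\cA\les\ve\sqrt N,\qquad\norm{w^2}_2\les\ve^2\sqrt N,\qquad\norm{\sigma}_1\les\ve^2N^2\leq\ve,\\
\norm{u}_3^3\les\ve^3N,\qquad\norm{Vu}_1\les\ve^2N .
\end{gathered}
\end{equation}
Zygmund's estimate $\norm{e^{it\partial_x^2}f}_{L^4([0,1]\times\T)}\les\norm{f}_2$ (see \cite{Zy}) and Duhamel's formula give $\norm{u}_{L^4([t,t+1]\times\T)}\les\ve$. Hence $b(t)=\ve^3\sqrt N+\norm{u(t)}_3^3$ satisfies
\begin{equation}\label{bb}
b\les\ve^3N,\qquad\int_0^Tb\les T\ve^3\sqrt N .
\end{equation}

\begin{lemma}\label{chain}
Assume \eqref{boot}. There are functions $A_n$ $(n\geq0)$ and $W_n$ $(n\geq1)$ with
\begin{equation}\label{close}
|A_n-e^{i\eta_n^2t}a_n|\les\frac{\ve^2N}{(n+1)^2},\qquad|W_n-e^{-in^3t}\wh v_n|\les\ve^2\sqrt N,
\end{equation}
such that, with $W_0=A_{-1}=0$,
\begin{align}
\dot A_n&=-i\alpha\big(W_{n+1}A_{n+1}+\ov{W_n}A_{n-1}\big)+e_n,&|e_n|&\les b+\frac{\ve^3N}{n+1},\label{Aeq}\\
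\dot W_n&=i\alpha nA_{n-1}\ov{A_n}+f_n,&|f_n|&\les\ve^3N .\label{Weq}
\end{align}
\end{lemma}

\begin{proof}
Let $g=v+w^2/6$. Since $(\partial_t+\partial_x^3)w=\sigma-\wh\sigma_0$, we have
\begin{equation}\label{geq}
(\partial_t+\partial_x^3)g=\alpha\rho'+\tfrac13w(\sigma-\wh\sigma_0).
\end{equation}
By \eqref{sizes}, $\norm{g}_2\les\ve N$, and for $\xi\neq0$
\[|\wh g_\xi|\les\ve|\xi|^{1/2},\qquad|(\partial_t-i\xi^3)\wh g_\xi|\les\ve^2\sqrt N|\xi|.\]
Define
\begin{align*}
e^{-i\eta_n^2t}A_n&=a_n+\alpha\sum_{\Omega_n(\xi)\neq0}\frac{\wh g_\xi\wh u_{\eta_n-\xi}}{\Omega_n(\xi)},\\
e^{in^3t}W_n&=\wh g_n+\frac\alpha2\sum_{\eta\neq\eta_n}\frac{\wh u_{\eta+n}\ov{\wh u_\eta}}{\eta-\eta_n}+\frac1{18}{\sum}^*\frac{\wh v_{\xi_1}\wh v_{\xi_2}\wh v_{\xi_3}}{\xi_1l_1l_2l_3}.
\end{align*}
Here $l_i=n-\xi_i$, and $\sum^*$ runs over $\xi_1+\xi_2+\xi_3=n$ with all $\xi_i,l_i\neq0$. The first bound in \eqref{close} follows from \eqref{Omlow} and Cauchy--Schwarz.

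We claim that for $\{p,q,r\}=\{1,2,3\}$,
\begin{equation}\label{tri}
{\sum}^*\frac{|\xi_p||\wh v_{\xi_q}||\wh v_{\xi_r}|}{|\xi_1l_1l_2l_3|}\les\ve^2N .
\end{equation}
Order the $|l_i|$ as $l_{max}\geq l_{med}\geq l_{min}$. Then $|\xi_i|\les l_{max}$ and $\sum^*(l_{med}l_{min})^{-2}\les1$. Let $c_\xi=|\xi|^{-1/2}|\wh v_\xi|$, so that $\norm{c}_{\ell^2}^2\les\ve^2N$. If $p=1$, the summand is $\les c_{\xi_2}c_{\xi_3}/(l_{med}l_{min})$. If $p=3$ and $|\xi_2|\leq4|\xi_1|$, it is $\les c_{\xi_1}c_{\xi_2}/(l_{med}l_{min})$. In both cases Cauchy--Schwarz applies. If $p=3$ and $|\xi_2|>4|\xi_1|$, then $|l_3|,|l_1-l_2|\ges|\xi_2|$. So $l_{med}\ges|\xi_2|$, the summand is $\les|\wh w_{\xi_1}||\wh w_{\xi_2}|$, and \eqref{sizes} applies. The case $p=2$ is symmetric, and \eqref{tri} is proved.

Since $|\wh v_\xi|\les\ve|\xi|$, it follows that $|e^{in^3t}W_n-\wh g_n|\les\ve^2$. This gives the second bound in \eqref{close}.

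Now differentiate $W_n$, using \eqref{geq} and the identities
\[(\eta+n)^2-\eta^2+n^3=2n(\eta-\eta_n),\qquad n^3-\xi_1^3-\xi_2^3-\xi_3^3=3l_1l_2l_3 .\]
The two sums cancel the non-resonant parts of $\alpha\rho'$ and of $-\frac16w(v^2-\int v^2)$. The resonant part of the former is $i\alpha na_{n-1}\ov{a_n}$. That of the latter is $-\frac i{6n}|\wh v_n|^2\wh v_n$, because $|\wh v_\xi|^2/\xi$ is odd, and it is $O(\ve^2\norm{v}_2)$. The term $w(\rho-\wh\rho_0)$ contributes $O(\ve^3\sqrt N)$. The nonlinear terms coming from the two sums are $O(\norm{Vu}_1\norm{u}_2)$ and, by \eqref{tri}, $O(\norm{\sigma}_1\ve^2N)$. All these errors are $O(\ve^3N)$. So is the error made in replacing $a_{n-1},a_n$ by $A_{n-1},A_n$, by \eqref{close}. This proves \eqref{Weq}.

In the equation for $a_n$ we substitute $\wh v_\xi=\wh g_\xi-\frac16\wh{(w^2)}_\xi$ for $\xi\neq0$. The terms with $w^2$ and with $\beta$ are $O(b)$. The sum in $A_n$ cancels the non-resonant terms with $g$, and leaves errors bounded by a constant times
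\[\ve^2\sqrt N\sum\frac{|\xi||\wh u_{\eta_n-\xi}|}{|\Omega_n(\xi)|}+\ve\norm{Vu}_1\sum\frac{|\xi|^{1/2}}{|\Omega_n(\xi)|}\les\ve^3\sqrt N+\frac{\ve^3N}{n+1}.\]
For the last sum we used partial fractions for $1/((\xi+n)(\xi-n-1))$ and H\"older's inequality. Rewriting the two resonant terms by means of $W$ and $A$ costs $O(\ve^3+\ve^3N(n+1)^{-3/2})$. This proves \eqref{Aeq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cascade}]
The implicit constants below do not depend on $C_0$. We will choose $C_0$ first, and then $\delta_0$ so that $\delta'=C_0\delta$ is small. By \eqref{boot}, \eqref{close} and the $L^2$ and $H^1$ bounds for $u$,
\begin{equation}\label{Asize}
\begin{gathered}
|W_n|\les\ve\sqrt n,\qquad\norm{A}_{\ell^2}\les\ve,\qquad n|A_n|\les\ve N,\\
\sum|A_n|\les\ve\sqrt N,\qquad\sum\sqrt{n+1}\,|A_n|\les\ve N .
\end{gathered}
\end{equation}
Also $|A_n|\les(n+1)^{-2}$, so all the series below converge uniformly.

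\emph{Step 1. The Manley--Rowe relations.} Put
\[x_n=|A_n|^2,\quad m_n=\sum_{j\geq n}x_j,\quad J_n=2\alpha\Im\big(\ov{W_n}A_{n-1}\ov{A_n}\big),\quad\Phi_n=\int_0^tJ_n .\]
By \eqref{Aeq} and \eqref{Weq},
\[\dot x_n=J_n-J_{n+1}+2\Re(\ov{A_n}e_n),\qquad\partial_t|W_n|^2=-nJ_n+2\Re(\ov{W_n}f_n).\]
Let $\nu_n=\ve^2n(1-n/N)_+$. For $n\geq1$ define $\ell_n$ and $\kappa_n$ by
\begin{equation}\label{MR}
\Phi_n-\Phi_{n+1}=x_n+\ell_n,\qquad|W_n|^2=\nu_n-n\Phi_n+\kappa_n .
\end{equation}
We integrate in time, using \eqref{bb}, \eqref{Asize}, and \eqref{close} at $t=0$. Since $T\ve^4N^{3/2}=\delta'\ve^2$, we obtain
\begin{equation}\label{defect}
\sup_nn|\ell_n|+\sum_n|\ell_n|+|m_0-\ve^2|\les\delta'\ve^2,\qquad|\kappa_n|\les\delta'\ve^2\sqrt{n/N}.
\end{equation}
As $\Phi_n\to0$ when $n\to\infty$, it follows that $\Phi_n=m_n+O(\delta'\ve^2)$ for $n\geq1$. Since $m_n\geq0$, we get $|W_n|^2\leq(1+C\delta')\ve^2n$, and hence $|\wh v_n|\leq\frac32\ve\sqrt n$. By continuity, \eqref{boot} holds on all of $[0,T]$.

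\emph{Step 2. Convexity.} Let $J=\sum J_n$ and $X=\sum nx_n$. In the absence of errors, $J=\dot X$. Set $Q_n=\ov{W_n}\,\ov{W_{n-1}}A_{n-2}\ov{A_n}$, with $Q_1=0$. Apart from the terms containing $e$ or $f$,
\[\partial_t\big(\ov{W_n}A_{n-1}\ov{A_n}\big)=i\alpha\big[|W_n|^2(x_{n-1}-x_n)-nx_{n-1}x_n+Q_{n+1}-Q_n\big].\]
The $Q_n$ disappear when we sum in $n$, and with them all dependence on the phases. By \eqref{Asize}, the omitted terms add up to $O(\ve^5N^2)=O(\delta\ve^4)$. Thus
\[\frac{\dot J}{2\alpha^2}=\sum_{n\geq0}\big(|W_{n+1}|^2-|W_n|^2\big)x_n-\sum_{n\geq1}nx_{n-1}x_n+O(\delta\ve^4).\]
By \eqref{MR}, with $\ell_0=\kappa_0=0$,
\[|W_{n+1}|^2-|W_n|^2=\nu_{n+1}-\nu_n+n(x_n+\ell_n)-\Phi_{n+1}+\kappa_{n+1}-\kappa_n .\]
Summation by parts gives
\[\sum_{n\geq1}n\big(x_n^2-x_{n-1}x_n\big)-\sum_{n\geq0}x_nm_{n+1}=\frac12\sum_{n\geq1}n(x_n-x_{n-1})^2-\frac12m_0^2 .\]
Suppose that $X\leq\ve^2N/8$ on $[0,T]$. Then $\sum\sqrt{(n+1)/N}\,x_n\les\ve^2$, and \eqref{defect} yields
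\begin{equation}\label{convex}
\frac{\dot J}{2\alpha^2}=\sum_{n\geq0}(\nu_{n+1}-\nu_n)x_n-\frac12m_0^2+\frac12\sum_{n\geq1}n(x_n-x_{n-1})^2+O(\delta'\ve^4).
\end{equation}
Since $\nu_{n+1}-\nu_n\geq\ve^2(1-(2n+1)/N)$ for all $n\geq0$, the right side is at least $\ve^4(\frac14-N^{-1}-C\delta')\geq\ve^4/8$. Hence
\[J(T)-J(0)\geq\tfrac14\alpha^2C_0\ve^3\sqrt N.\]
On the other hand $|J|\les\ve\sqrt{m_0X}\les\ve^3\sqrt N$. For large $C_0$ this is a contradiction.

So $X>\ve^2N/8$ at some time in $[0,T]$. At that time $\sum n|a_n|^2\ges\ve^2N$ by \eqref{close}. As $\sum|a_n|^2\leq\ve^2$, H\"older's inequality gives $\sum n^{4k}|a_n|^2\ges\ve^2N^{4k}$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
(a) Fix $T\geq1$, and let $\Gamma\geq1$ be a large constant. Let $N_1$ be the least power of $2$ with $N_1\geq n_0$ and $N_1^{5/2}\geq\Gamma T$. For dyadic $N\geq N_1$, Proposition \ref{long} with $\Delta=n/4$ and \eqref{rsum} give
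\[\sum_{N<n\leq2N}\ \sup_{0\leq t\leq T}|\wh v_n(t)|\les\sum_{N<n\leq2N}|\wh v_n(0)|+N^{-1}+TN^{-3}\les N^{-1/2}.\]
So there is a set $S\subset(N,2N]$ with $\#S\geq N/2$ on which $\sup_{[0,T]}|\wh v_n|\les N^{-3/2}$. Apply Lemma \ref{flux} to this set. With $K=N^2$ and $y=Y(K/100)$ we get
\begin{align*}
Y(3K)^2&\les\norm{P_{\geq K/2}u_0}_2^2+T\big(N^{-5/2}y^2+N^{-6}y+N^{-10}\big)\\
&\les\norm{P_{\geq K/2}u_0}_2^2+\Gamma^{-1}Y(3K/4^5)^2+\Gamma T^2K^{-6}+TK^{-5}.
\end{align*}
For $\Lambda\geq1$ let $\Sigma=\sum_{N\geq N_1}\min(K,\Lambda)^{2k}Y(3K)^2$. This dyadic sum is finite because $Y(M)\les M^{-1}$. Put $K_1=N_1^2$. Since $k<5/2$ and $\Gamma T\leq K_1^{5/4}$, summing the previous inequality gives
\[\Sigma\les\norm{u_0}_{H^k}^2+\Gamma^{-1}\Sigma+K_1^{2k-2}.\]
Here the first five values of $Y(3K/4^5)$ were estimated by the $H^1$ norm. We fix $\Gamma$ large, absorb the middle term and let $\Lambda\to\infty$. The frequencies below $3K_1$ are controlled by the $H^1$ norm. Therefore
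\[\sup_{0\leq t\leq T}\norm{u(t)}_{H^k}\les\norm{u_0}_{H^k}+K_1^{k-1},\qquad K_1\sim T^{4/5}.\]

(b) In Proposition \ref{cascade} take $\ve=\delta N^{-2}$. The data have norm $O(\delta)$ in $\cH^{k,1}$, and we fix $\delta\leq\delta_0$ so that this norm is at most $R$. Let $N$ be the integer part of $(\delta T/C_0)^{2/5}$. Then at some time in $[0,T]$ we have $\norm{u}_{H^k}\ges\delta N^{2k-2}\geq cT^{4(k-1)/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(a) Use Proposition \ref{long} with $\Delta=n/4$ for all $n>n_0$. By \eqref{zeta1},
\[\norm{n^r(\zeta_n-\Theta_n\wh v_n)}_{\ell^2}\les1+\norm{v}_{H^{r-1/2}},\qquad1\leq r\leq3 .\]
Applying this with $r=s,s-\frac12,\dots$ shows that $1+\norm{v}_{H^s}\sim1+\norm{n^s\zeta_n}_{\ell^2}$ at each time, in the sense that each side is finite when the other is. It therefore suffices to estimate $\zeta_n(t)$ for $0\leq t\leq T$, where $T\geq1$. By \eqref{zeta2},
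\begin{equation}\label{dn}
d_n:=|\zeta_n(t)-\zeta_n(0)|\les n\int_0^T|r_n|+Tn^{-4}.
\end{equation}
Together with \eqref{rsum} this gives
\[\norm{n^sd_n}_{\ell^2(n>T^{2/3})}\les T\,(T^{2/3})^{s-3}=T^{2s/3-1}.\]
For the other frequencies we prove that, for dyadic $N\geq n_0$,
\begin{equation}\label{block}
\sum_{N<n\leq2N}|\zeta_n(t)|^2\les\sum_{N<n\leq2N}|\zeta_n(0)|^2+TN^{-9/2}.
\end{equation}
This is enough, because $\sum_{N\leq T^{2/3}}TN^{2s-9/2}\les T^{4s/3-2}$ when $s>9/4$.

By \eqref{dn} and \eqref{rsum}, $\sum_{N<n\leq2N}d_n\les TN^{-3}$. Let $S$ be the set of $n\in(N,2N]$ with $d_n\geq N^{-3/2}$. Then $\#S\les TN^{-3/2}$, and the sum of $d_n^2$ over the other $n\in(N,2N]$ is $O(TN^{-9/2})$. On $S$ we use that the long wave can grow only by moving the mass of $u$. By \eqref{zeta1} and \eqref{zeta2},
\[\partial_t\frac{|\zeta_n|^2}n=-2\alpha\Im\big(\ov{\wh v_n}r_n\big)+O\big(N^{-2}|r_n|+N^{-5}|\zeta_n|\big).\]
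We have $\sum_S|\zeta_n|\les N^{-1/2}$, $y\les N^{-2}$ and $0\leq NM_S\leq\#S\,y^2$. Hence Lemma \ref{flux} gives
\[\Big|\sum_{n\in S}\frac{|\zeta_n(t)|^2-|\zeta_n(0)|^2}n\Big|\les\#S\,N^{-4}+TN^{-6}+TN^{-11/2}\les TN^{-11/2}.\]
This proves \eqref{block}.

(b) For $j\geq1$ let $\mathcal O_j$ be the set of data in $\cH^{1,s}$ such that $\norm{v(t)}_{H^s}>j\omega(t)t^{2s/3-1}$ for some $t>j$. This set is open, since the flow is continuous on $\cH^{1,1}$ and the $H^s$ norm is lower semicontinuous there. By Baire's theorem it remains to show that $\mathcal O_j$ is dense.

Take a pair of trigonometric polynomials in $\cH^{1,s}$, and let $0<\delta<1$. Add to the first component the function
\[\delta n^{-2}\big(e^{i\eta_{n-1}x}+e^{i\eta_nx}\big),\]
whose $H^1$ norm is $O(\delta)$. For large $n$ the new data satisfy $a_{n-1}(0)=a_n(0)=\delta n^{-2}$ and $\wh v_m(0)=0$ for $|m-n|\leq1$. We use Proposition \ref{long} with $\Delta=0$. It gives $|\wh v_m(t)|\les n^{-3/2}$ for these $m$ and $t\leq n^{3/2}$. Let $T=c\delta n^{3/2}$, with $c>0$ small and independent of $n$. By Lemma \ref{mode}, on $[0,T]$,
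\[\big|e^{i(\eta_m^2+2\beta\norm{u}_2^2)t}a_m(t)-\delta n^{-2}\big|\leq\tfrac1{10}\delta n^{-2},\qquad m=n-1,\ n .\]
Since $\eta_n^2-\eta_{n-1}^2=n^3$, it follows that $|e^{-in^3t}r_n^0-\delta^2n^{-4}|\leq\frac14\delta^2n^{-4}$. By Lemma \ref{hill}(c), $e^{in^3t}\Theta_n(t)=\Theta_n(0)+O(n^{-1/2})$. Integrating \eqref{zeta2} and using \eqref{zeta1}, we find for large $n$
\[|\wh v_n(T)|\geq\tfrac12|\alpha|\delta^2n^{-3}T-Cn^{-2}.\]
Thus $\norm{v(T)}_{H^s}\geq c'T^{2s/3-1}$, with $c'>0$ independent of $n$. As $n\to\infty$ we have $T\to\infty$ and $\omega(T)\to0$. So the perturbed data belong to $\mathcal O_j$ for large $n$.
\end{proof}

\begin{remark}
Let $s>1$, and take $\ve=\delta N^{-1-s}$ in Proposition \ref{cascade}. This shows that on every ball of $\cH^{s,s}$ centered at the origin, the supremum of $\norm{u(t)}_{H^s}$ over the data and over $0\leq t\leq T$ is at least $cT^{2(s-1)/(2s+3)}$ for large $T$. We do not know whether this exponent is optimal.
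\end{remark}

\end{document}
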